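# Rigidity of partially ordinary $p$-adic cohomology classes of congruence subgroups of $GL(3,\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

Ash, Pollack and Stevens call a Hecke eigenclass *$p$-adically rigid* if twisting is the only way to move it in a $p$-adic family with dense classical points. They conjecture that a finite slope cuspidal eigenclass for $GL(3)$ is rigid unless it is essentially selfdual. Their main result ([Ash-Pollack-Stevens 08], Theorem 9.4) confirms this for the ordinary classes of level 89 at $p=3$ and of level 61 at $p=5$. Each case needs a machine computation in a second weight, and they point out that the method is unlikely to reach any non-ordinary class.

We prove the conjecture, without computation, for all classes that are ordinary for exactly one of the two maximal parabolic subgroups. An eigenclass of Iwahori level at $p$ has two *slopes*, the valuations of its eigenvalues under the operators $U_1,U_2$ attached to these parabolics.

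**Theorem 0.1.** *Let $p$ be any prime. A cuspidal eigenclass for $GL(3)$, of any weight and any tame level, is $p$-adically rigid if exactly one of its two slopes is zero.*

We deduce this from a finiteness theorem in which the weight is unrestricted.

**Theorem 0.2.** *Fix $p$, a tame level $N$ and a real number $h$. Up to twist, only finitely many cuspidal eigenpackets of tame level $N$ come from eigenclasses with slopes $(s,0)$ or $(0,s)$, where $0<s\le h$.*

**Corollary 0.3.**

*(1) Let $\pi$ be any cuspidal representation of $GL(3)/\mathbb Q$ with cohomology for trivial coefficients. For all $p$ in a set of Dirichlet density one, there is an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$ for which $\pi$ has a $p$-adically rigid refinement.*

*(2) The symmetric square of a non-CM newform of weight at least 2, ordinary at $p$ and of level prime to $p$, has a $p$-adically rigid refinement. Hence for every $p$ there are infinitely many rigid eigenclasses that are essentially selfdual.*

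We do not prove the full conjecture. Our results say nothing when both slopes are zero, which is the case of the two examples above, or when both are positive.

Part (2) of the corollary shows that the converse of the conjecture, suggested in [Ash-Pollack-Stevens 08], fails as stated there. It agrees with the expectation recorded in [Barrera-Graham-Williams 23] that the refinement must be selfdual as well. Families through selfdual refinements are constructed in [Xiang 18]. Rigid forms on other groups appear in [Calegari-Mazur 09], [Bellaïche 10], [Serban 22] and [Clare-Hunt 26].

The proof passes to the Levi factor $GL(2)$. The part of completed cohomology that is ordinary for one maximal parabolic is a Banach representation of $GL_2(\mathbb Q_p)$. Since there are no cusp forms of non-selfdual weight, the cusp forms survive in a quotient whose dual is a torsion Iwasawa module. We show that such a representation carries no family of positive slope. The torsion relation is a differential equation, which forces a family to have finite degree over weight space, and a family of finite degree must be ordinary.

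Torsion relations were used to bound multiplicities in [Fu 24], building on [Ardakov-Wadsley 14]. For quaternionic eigencurves, the fact that components of finite degree are ordinary is due to [Hattori-Newton 20], following an argument of Chenevier and using [Diao-Liu 16] and [Liu-Wan-Xiao 17]. We need it for arbitrary Banach representations, and we adapt ideas from those papers to prove it.

Section 1 fixes definitions. Section 2 states the theorem on $GL_2(\mathbb Q_p)$ and reduces it to two propositions, which are proved in Sections 3 through 5. Section 6 proves Theorem 0.2, and Section 7 proves Theorem 0.1 and the corollary.

## Section 1: Eigenpackets, Slopes and Rigidity

Fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$ and normalize $v(p)=1$. Let $N$ be prime to $p$, and let $K^p$ be the principal congruence subgroup of level $N$ away from $p$. For a dominant weight $\lambda$, let $V_\lambda$ be the irreducible representation of highest weight $\lambda$.

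Let $H^*(\lambda)$ be the cohomology of $GL(3)/\mathbb Q$ with coefficients in $V_\lambda^\vee$, level $K^p$, and Iwahori level at $p$. It carries the Hecke operators $T(\ell,i)$ for $\ell\nmid Np$. It also carries $U_1$ and $U_2$, the smooth double coset operators of $\delta_1=\mathrm{diag}(p,1,1)$ and $\delta_2=\mathrm{diag}(p,p,1)$ multiplied by $\lambda(\delta_i)$. Their eigenvalues are nonzero and integral. The valuations $(s_1,s_2)$ of these eigenvalues are the slopes of an eigenclass.

An *eigenpacket* with values in $A$ consists of a weight $(\chi_1,\chi_2,\chi_3)$, where the $\chi_i:\mathbb Z_p^\times\to A^\times$ are continuous characters, and of values for the $T(\ell,i)$ and for $U=U_1U_2$. It is *arithmetic* if it occurs in some $H^*(\lambda)$. It is then *cuspidal* if it occurs in the cuspidal cohomology, and *Eisenstein* otherwise. Twisting by a character $\psi$ of $\mathbb Z_p^\times$ multiplies each $\chi_i$ by $\psi$, rescales the $T(\ell,i)$ accordingly, and does not change $U$.

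**Definition 1.1** ([Ash-Pollack-Stevens 08], §3). Let $A$ be a domain that is either affinoid or complete semilocal noetherian with finite residue fields. An *arithmetic deformation* of $\varphi_0$ is an $A$-valued eigenpacket $\varphi$, with a point $x$ at which it specializes to $\varphi_0$, such that the arithmetic specializations are Zariski dense in every affinoid neighborhood of $x$. We call $\varphi_0$ *rigid* if every arithmetic deformation is a twist of $\varphi_0$ by an $A$-valued character. An eigenclass is rigid if its eigenpacket is.

The cited paper uses level $\Gamma_0(N)$. Our level allows more deformations, so rigidity in our sense implies rigidity in theirs.

A cuspidal eigenpacket occurs in $H^2(\lambda)$, and after a twist its weight is $\lambda(g)=(g,0,-g)$ with $g\ge0$ ([Borel-Wallach 00], [Clozel 90]). Let $\pi$ be the corresponding unitary cuspidal representation, and let $\alpha_1,\alpha_2,\alpha_3$ be the parameters of the unramified principal series containing $\pi_p$. Their product is a root of unity.

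The eigenvalues of $(U_1,U_2)$ on $\pi$ are $(p^{g+1}\alpha_1,\ p^{g+1}\alpha_1\alpha_2)$ for certain orderings of the $\alpha_i$, called the *refinements* of $\pi$. All orderings occur if $\pi_p$ is unramified. With $\sigma_i=v(\alpha_i)$,
$$s_1=g+1+\sigma_1,\qquad s_2=g+1-\sigma_3. \tag{1.1}$$

**Lemma 1.2.** *If $\pi$ has a refinement with slopes $(s,0)$, then $s\le g+1$, and no refinement of $\pi$ has two positive slopes with sum $s$.*

**Proof.** We have $(\sigma_1,\sigma_2,\sigma_3)=(s-g-1,\,-s,\,g+1)$. If $\alpha_1/\alpha_2\ne p^{\pm1}$, then $(\alpha_2,\alpha_1,\alpha_3)$ is also a refinement, and its first slope $g+1-s$ is nonnegative. Otherwise $|2s-g-1|=1$. In both cases $s\le g+1$.

A refinement with positive slopes $(s_1',s_2')$ has the valuation $g+1$ in the first or second position. Then $s_1'=2g+2$ or $s_2'=g+1+s_1'$, so $s_1'+s_2'>s$. ∎

Let $\mathbb T^{Eis}$ be the closure of the algebra of the $T(\ell,i)$ in the product of the coefficient rings of all Eisenstein systems of tame level $N$. Here any weight and any level at $p$ are allowed.

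**Lemma 1.3.** *No cuspidal system of eigenvalues for the $T(\ell,i)$ extends continuously to $\mathbb T^{Eis}$, and none is a pointwise limit of Eisenstein systems of tame level $N$.*

**Proof.** Eisenstein systems have reducible Galois representations. By the Chebotarev theorem these glue to a continuous three-dimensional determinant over $\mathbb T^{Eis}$. Its trace satisfies $\det(\mathrm{tr}(g_ig_j))_{i,j\le9}=0$ for all $g_1,\dots,g_9$. The Galois representation of a cuspidal system is irreducible ([Böckle-Hui 24], Theorem 1.2), so it violates this identity.

There are finitely many mod $p$ systems of tame level $N$. So $\mathbb T^{Eis}$ is a quotient of a finite product of deformation rings of determinants, and is topologically generated by finitely many Hecke operators [Chenevier 14]. A pointwise limit of Eisenstein systems therefore extends continuously to it. ∎

## Section 2: Torsion Representations of $GL_2(\mathbb Q_p)$

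In Sections 2 through 5, $G=GL_2(\mathbb Q_p)$ and $K=GL_2(\mathbb Z_p)$. The field $E$ is a finite extension of $\mathbb Q_p$, enlarged when necessary, with integers $\mathcal O$ and uniformizer $\varpi$. A *representation* is an admissible unitary $E$-Banach representation $\Pi$ of $G$. We call $\Pi$ *torsion* if its dual $\Pi^*$ is a torsion module over $\mathcal O[[H]][1/p]$ for one, equivalently every, torsion-free open pro-$p$ subgroup $H$.

Put $q=p$ for odd $p$ and $q=4$ for $p=2$, and let $\gamma=\exp(q)$. Fix a component $\mathcal W$ of the space of characters $\kappa$ of $\mathbb Z_p^\times$. It is an open disc with coordinate $T=\kappa(\gamma)-1$, and we put $\Lambda=\mathcal O[[T]]$.

Let $\Pi(\kappa)$ be the space of locally analytic vectors on which every upper triangular $b\in K$ acts by $\kappa(b_{11})$. It carries the operator
$$U_p=\sum_{j=0}^{p-1}u_j,\qquad u_j=\begin{pmatrix}p&j\\0&1\end{pmatrix}.$$

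**Theorem 2.1.** *Let $\Pi$ be torsion and let $h>0$. Every affinoid in $\mathcal W$ contains only finitely many $\kappa$ for which $\Pi(\kappa)$ has a common eigenvector of $U_p$ and the central element $p$, with $U_p$-eigenvalue of valuation in $(0,h]$.*

We may assume that $p$ acts trivially. Indeed, let $z$ be its action, and define $y(v_1,v_2)=(zv_2,v_1)$ on $\Pi\oplus\Pi$. Then $y^2=z$. Twisting the action of $g$ by $y^{-v(\det g)}$ makes $p$ act trivially, preserves the action of $K$, and multiplies the eigenvalues in question by units.

The next lemma is a variant of a construction of [Breuil-Paškūnas 12].

**Lemma 2.2.** *There is a closed embedding $\Pi\subset\Pi'$, where $p$ acts trivially on the representation $\Pi'$ and the dual of the unit ball of $\Pi'$ is free over $\mathcal O[[K]]$.*

**Proof.** Let $\mathcal M$ be the dual of the unit ball of $\Pi$. Choose a surjection $\mathcal F\to\mathcal M$ from a finite free $\mathcal O[[K]]$-module. Conjugating by $\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ gives a surjection $\mathcal F'\to\mathcal M$ from a free module of the same rank for the conjugate subgroup $K'$.

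Over the semiperfect ring $\mathcal O[[K\cap K']]$, the modules $\mathcal F$ and $\mathcal F'$ are free of the same rank. Each surjection is the sum of a projective cover of $\mathcal M$ and a zero map. By the Krull-Schmidt theorem there is a $K\cap K'$-isomorphism $\mathcal F\cong\mathcal F'$ over $\mathcal M$.

The group $G^0=\{g:\det g\in\mathbb Z_p^\times\}$ is the amalgam of $K$ and $K'$ along $K\cap K'$. So it acts on $\mathcal F$, compatibly with its action on $\mathcal M$. Let $p$ act trivially and induce from the index two subgroup $p^{\mathbb Z}G^0$ to $G$. The result is free over $\mathcal O[[K]]$ and surjects onto $\mathcal M$. Now dualize. ∎

We next describe $U_p$ on $\Pi'$. Let $I\subset K$ be the group of matrices that are upper triangular modulo $q$. Let $e_1,\dots,e_d$ be a basis of the dual of the unit ball of $\Pi'$ as a right $\mathcal O[[I]]$-module, and put $\bar n(z)=\left(\begin{smallmatrix}1&0\\z&1\end{smallmatrix}\right)$.

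A vector $v$ on which upper triangular matrices in $K$ act by a character $(\chi_1,\chi_2)$ is the same as a $d$-tuple of continuous functions $y_i(z)=\langle e_i,\bar n(qz)v\rangle$ on $\mathbb Z_p$. It is locally analytic exactly when the $y_i$ are. We have
$$\bar n(qz)\,u_j=u_j\begin{pmatrix}1-jqz&-qj^2z/p\\ pqz&1+jqz\end{pmatrix},$$
and each $e_iu_j$ is an $\mathcal O[[I]]$-combination of the $e_l$. It follows that $U_p$ is a $d\times d$ matrix whose entries are integrals, against $\mathcal O$-valued measures, of unit multiples of operators
$$y(z)\longmapsto(\chi_1/\chi_2)(Cz+D)\,y\Big(\frac{Az+B}{Cz+D}\Big),\qquad p\mid A,\quad q\mid C,\quad D\in\mathbb Z_p^\times .$$

Suppose $\chi_1/\chi_2$ is the universal character. By Proposition 3.14 of [Liu-Wan-Xiao 17], the $(m,n)$ entry of such an operator in the basis $\binom zn$ lies in $(p,T)^{\max(m-\lfloor n/p\rfloor,0)}$. Expanding principal minors, we find that the characteristic series $F(T,X)=\sum c_nX^n$ of $U_p$ in weight $(\kappa,1)$ satisfies
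$$c_n\in(p,T)^{\mu(n)}\subset\Lambda,\qquad \mu(n)=\sum_{i<n}\big(\lfloor i/d\rfloor-\lfloor i/pd\rfloor\big). \tag{2.1}$$

Let $\mathcal S_r$ be the space of tuples whose $n$-th Mahler coefficients have norm $o(p^{-rn})$. The same estimate shows that $U_p$ is compact on $\mathcal S_r$ over the disc $v(T)\ge\rho$, for $0<r<\rho\le1$, with characteristic series $F$. These spaces exhaust the locally analytic vectors as $r\to0$, and $F$ does not depend on $r$. So all eigenvectors of weight $\kappa$ with nonzero eigenvalue lie in a single $\mathcal S_r$.

Let $\mathcal Z\subset\mathcal W\times\mathbb G_m$ be the curve $F(T,1/a)=0$. Each irreducible component of $\mathcal Z$ is cut out by an irreducible Fredholm series $F_0\in\Lambda[[X]]$, and $F/F_0$ is again a Fredholm series ([Coleman-Mazur 98], §1.3; [Conrad 99], §4).

**Proposition 2.3.** *If $\Pi$ is torsion, then for all $\kappa$ outside a countable set, $\Pi(\kappa)\cap\mathcal S_r$ is finite-dimensional for every $r$.*

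**Proposition 2.4.** *If an irreducible factor $F_0$ of $F$ is a polynomial in $X$, then $a$ is a unit at every point of the corresponding component.*

**Proof of Theorem 2.1.** Let $\Sigma\subset\mathcal Z$ be the set of $(\kappa,a)$ such that $U_p$ has eigenvalue $a$ on $\Pi(\kappa)$. This set is Zariski closed. Indeed, locally on $\mathcal Z$, Riesz theory gives a finite projective module $\mathcal P$ containing the relevant eigenvectors. Then $\Sigma$ is the locus where $U_p-a$ and the projection to $\Pi'/\Pi$ have a common kernel on $\mathcal P$, which is a determinantal condition.

If the theorem fails, $\Sigma$ has infinitely many points of positive slope in an affinoid of $\mathcal Z$. It therefore contains an irreducible component with a point of positive slope. By Proposition 2.4 the corresponding $F_0$ is not a polynomial. So for all $\kappa$ outside a countable set, $F_0(\kappa,X)$ has infinitely many zeros. They give infinitely many independent eigenvectors in $\Pi(\kappa)\cap\mathcal S_r$, contradicting Proposition 2.3. ∎

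## Section 3: Proof of Proposition 2.3

For $c\ge1$, let $H_c\subset SL_2(\mathbb Z_p)$ and $Z_c\subset\mathbb Z_p^\times$ be the congruence subgroups of level $p^{c+3}$, with $Z_c$ viewed in the center. Choose finitely many generators $e$ of $\Pi^*$ over $\mathcal O[[H_c\times Z_c]][1/p]$, and nonzero elements $f_e$ of this ring with $ef_e=0$. For each $c$, only finitely many $\kappa\in\mathcal W$ specialize some $f_e$ to zero. We exclude these countably many weights.

Fix one of the remaining $\kappa$, enlarge $E$ to contain its values, and let $k$ be its derivative at 1. Given $r$, take $c$ so large that:

- $p^ck\in\mathcal O$;
- $\kappa(1+p^cz)$ is given by a power series converging on the closed unit disc;
- the same holds for $\bar n(p^cz)v$, for every $v\in\Pi(\kappa)\cap\mathcal S_r$.

Such a $v$ is determined by the finitely many series $y(z)=\langle e,\bar n(p^cz)v\rangle\in E\langle z\rangle$.

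Replacing $e$ by $eg$, for $g=(g_{ij})\in H_c$, replaces $y$ by
$$\kappa(g_{11}+g_{12}p^cz)\;y\Big(\frac{p^{-c}g_{21}+g_{22}z}{g_{11}+g_{12}p^cz}\Big).$$
Put $\partial=d/dz$, and let $\mathcal D$ be the $p$-adic completion of $\mathcal O[z,p\partial]$. The three standard generators of $H_c$ act as the exponentials of
$$p^3\partial,\qquad p^{c+3}(k-2z\partial),\qquad p^{2c+3}(kz-z^2\partial),$$
which lie in $p^2\mathcal D$. So $\mathcal O[[H_c]]$ acts through $\mathcal D$. Let $f\in\mathcal O[[H_c]]$ be the specialization of $f_e$, scaled to be nonzero modulo $\varpi$. It acts as an operator $L\in\mathcal D$, and $Ly=0$.

We claim that $L\ne0$. Otherwise $f$ kills all polynomials, and hence all continuous functions on $p^3\mathbb Z_p$, the $H_c$-orbit of $0$. So the module of locally constant $\mathbb F_p$-valued functions on this orbit has nonzero annihilator in $\mathbb F_p[[H_c]]$. For every $p$, each prime ideal of this ring is zero or maximal ([Ardakov-Wei-Zhang 08], Theorem C). The annihilator therefore contains a power of the maximal ideal, and an open subgroup acts trivially on the orbit. This is false, which proves the claim.

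It remains to bound the kernel of $L$. Rescale $L=\sum a_n(z)(p\partial)^n$ so that $\max\|a_n\|=1$, and let $\nu$ be the largest index with $\|a_\nu\|=1$. Choose $z_0\in\overline{\mathbb Z}_p$ with $|a_\nu(z_0)|=1$. For a solution $y$, put $w_n=((p\partial)^ny)(z_0)$, so that $w_n\to0$.

Suppose that $y\ne0$ and $w_0=\dots=w_{\nu-1}=0$. Let $n_0\ge\nu$ be the first index at which $|w_n|$ is maximal. Since $\mathcal D/p\mathcal D$ is commutative, applying $(p\partial)^{n_0-\nu}$ to $Ly=0$ gives
$$\Big|\sum_na_n(z_0)\,w_{n+n_0-\nu}\Big|\le|p|\,|w_{n_0}|.$$
The term $n=\nu$ has norm $|w_{n_0}|$ and all the others are smaller, a contradiction. Thus $\dim\ker L\le\nu$, and the proposition follows. ∎

## Section 4: Zeros of the Leading Coefficient

Let $F_0=1+b_1X+\dots+b_DX^D$ be an irreducible polynomial factor of $F$, with $b_D\ne0$. Proposition 2.4 amounts to saying that $b_D$ is a unit of $\Lambda$. This follows from Lemma 4.1 below, Lemma 5.1, and Weierstrass preparation.

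**Lemma 4.1.** *The function $b_D$ has no zero on $\mathcal W$.*

We use two results from the $p$-adic local Langlands correspondence, both valid for all $p$.

**(a)** The category of locally admissible smooth $\mathcal O$-torsion representations of $G$ with a given central character is a product of blocks. After enlarging $E$, the deformation ring of a two-dimensional pseudocharacter of $G_{\mathbb Q_p}$ acts functorially on the objects of a given block, compatibly with Colmez's functor ([Paškūnas-Tung 21], Theorem 1.2).

**(b)** Let $k$ be an integer and $0<v(a)<k/2$. Consider the tensor product of $\mathrm{Sym}^k$ with an unramified principal series, normalized so that $p$ acts trivially and $U_p$ has eigenvalue $a$. Its universal unitary completion is admissible and absolutely irreducible. In a suitable normalization of Colmez's functor it corresponds to the irreducible crystalline representation $W_{k,a}$, with Frobenius eigenvalues $a,\ p^{k+1}/a$ and Hodge filtration jumps $0,\ k+1$ ([Berger-Breuil 10], [Colmez 10]).

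**Proof of Lemma 4.1.** Suppose that $b_D$ has a zero.

*Step 1: a family of Galois representations.* The central element $\gamma$ has a square root $y$ on $\Pi'$, commuting with $G$ and generating a continuous action of $\mathbb Z_p$. For $p=2$ this requires replacing $\Pi'$ by $\Pi'\oplus\Pi'$, as in Section 2. Let $\eta$ be the operator-valued character of $\mathbb Q_p^\times$ that sends $\gamma$ to $y$ and is trivial on $p$ and on the roots of unity.

Let $\Pi''$ be the summand of $\Pi'$ on which the central roots of unity act as prescribed by $\mathcal W$. Twisted by $\eta^{-1}\circ\det$, it has a central character. Its quotient by the unit ball is locally admissible, being the union of the admissible subrepresentations killed by $p^n$ and $y^{p^n}-1$. Only finitely many blocks occur, since each block component meets the admissible subrepresentation killed by $\varpi$ and $y-1$.

Apply (a), adjoin $y$, and twist back. We obtain a complete semilocal noetherian ring $R$ that acts on the unit ball of $\Pi''$ and commutes with $G$, together with a two-dimensional pseudocharacter $\tau:G_{\mathbb Q_p}\to R$.

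Let $v$ be an eigenvector of $R$ and $U_p$, of weight $x\mapsto x^k$ and with $0<v(a)<k/2$. If $Y$ is the lowering operator, then $Y^{k+1}v$ has the non-integral $U_p$-eigenvalue $p^{-k-1}a$, so it vanishes. Thus $v$ is locally algebraic and generates the representation in (b). Consequently $\tau$ specializes at $v$ to the trace of $W_{k,a}$.

The ring $R$ acts on the modules $\mathcal P$ of Section 2. The construction of [Buzzard 07] gives an eigencurve that is finite and surjective over $\mathcal Z$. Take the normalization of an irreducible component lying over $F_0=0$. It is finite over $\mathcal W\setminus\{b_D=0\}$. The elements of $R$ and the function $a$ are bounded by 1 on it, so their characteristic polynomials have coefficients in $\Lambda$. They therefore lie in a normal domain $\mathbb I$ finite over $\Lambda$.

After a further finite extension of $\mathbb I$, the pseudocharacter $\tau$ is the trace of a locally free family $V$ on the smooth irreducible curve $C$ attached to $\mathbb I$. The norm of $a$ is a power of $\pm b_D$, so $a$ vanishes at some point $x_0\in C$. In particular $a$ lies in the maximal ideal of $\mathbb I$, and $v(a)>0$ everywhere.

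At every point of integer weight $k$ with $b_D\ne0$ and $v(a)<k/2$, the specialization of $V$ is $W_{k,a}$. These points are Zariski dense, and those with $k$ arbitrarily large accumulate at each of them. So on $C\setminus\{a=0\}$ the family $V$ is weakly refined in the sense of [Liu 15]. Its Sen weights on $C$ are $0$ and $-w$, where $w$ is the nonconstant function interpolating $k+1$.

For an affinoid $\mathrm{Sp}\,A\subset C$, put $L_J(A)=(D^+_{dif}(V_A)/t^J)^\Gamma$, computed at a sufficiently high cyclotomic level. Theorems 0.1.3 and 0.3.2 of [Liu 15], with the comparison of [Bellovin 15] recalled in §3 of [Diao-Liu 16], give
$$D^+_{cris}(V_A)^{\varphi=a}\xrightarrow{\ \sim\ }L_J(A)\qquad\text{if }a\in A^\times\text{ and }J>\max v(a). \tag{4.1}$$

*Step 2: periods on a disc.* Choose a closed disc $\mathrm{Sp}\,S$ about $x_0$, with $S=E\langle u\rangle$. We take it so small that $V_S$ is free and, up to factors congruent to 1 modulo $\varpi$,
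$$a=c\,u^m,\qquad w-w(x_0)=c'u^{m'},\qquad m,m'\ge1.$$
Put $h=v(c)$ and $L_J=L_J(S)$.

Each $L_J$ is the kernel of a map of finite free modules, so it commutes with flat base change. By Sen theory $L_1$ is free of rank one. The Sen weights of $t^JD_{Sen}$ are $J$ and $J-w$. Hence $L_{J+1}\to L_J$ is injective, and its cokernel is killed by $w-J$.

Call $J$ *bad* if this cokernel is supported at some $x\ne x_0$. Then $w(x)=J$, and (4.1) gives $J\le v(a(x))=h+m\,v(u(x))$. It follows that
$$v(J-w(x_0))\ge c_1J-c_2$$
for constants $c_1>0$ and $c_2$. Two bad integers $J<J'$ thus satisfy $J'\ge p^{c_1J-c_2}$. So there are $o(\log J)$ bad integers below $J$. Each cokernel has length at most $m'$, and at most one of them is supported at $x_0$.

Fix $J_0>h$ and a generator $e_0$ of $L_{J_0}$. For $J\ge J_0$, the image of $L_J$ in $L_{J_0}$ is generated by $G_Je_0$, where $G_J$ is a monic polynomial of degree
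$$d_J=o(\log J).$$
By (4.1), $G_J$ has no zero on the circle $|u|=1$, so $G_J\equiv u^{d_J}$ modulo $\varpi$.

Use (4.1) to lift $e_0$ to a crystalline period $e$ over this circle, with $\varphi(e)=ae$. In a basis of $V_S$, write
$$G_Je=\sum_{i\in\mathbb Z}f_iu^i .$$
The $f_i$ have coordinates in $B^+\otimes E$, where $B^+=\bigcap\varphi^n(B^+_{cris})$. Modulo $t^J$, the period $G_Je$ extends over the whole disc. Hence $f_i\in\mathrm{Fil}^J$ for all $i<0$.

*Step 3: an estimate.* The ring $B^+$ has multiplicative norms
$$\Big|\sum p^n[x_n]\Big|_\nu=\max_n\ p^{-n}|x_n|^{1/p^\nu},\qquad\nu\ge0.$$
They satisfy
$$|f|_\nu\le|f|_{\nu+1},\qquad|\varphi f|_{\nu+1}=|f|_\nu,\qquad|\theta\varphi^{-\nu}f|\le|f|_\nu .$$
An element $f\in\mathrm{Fil}^J$ is divisible by $\xi^J$, where $\xi=[p^\flat]-p$ and $|\xi|_\nu=p^{-1/p^\nu}$. Applying the first inequality to the quotient gives
$$|f|_\nu\le p^{-J(p-1)/p^{\nu+1}}\,|f|_{\nu+1}. \tag{4.2}$$

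Extend these norms to Laurent series by taking the maximum over the coefficients. From $\varphi(e)=ae$ we get
$$|G_Je|_\nu=p^{h\nu}|e|_0,\qquad\theta\varphi^{-\nu}(G_Je)=a^{-\nu}G_J\,\theta(e).$$
Here $\theta(e)\ne0$, because $L_{J_0}\to L_1$ is injective.

Let $i_0$ be an index at which the coefficient of $\theta(e)$ has maximal norm. The coefficient of $u^i$ in $a^{-\nu}G_J\theta(e)$, for $i=i_0+d_J-m\nu$, then has norm $p^{h\nu}|\theta(e)|$. Take the least $\nu\ge0$ for which $i<0$, so that $\nu=o(\log J)$. Applying (4.2) to $f_i$ gives
$$p^{h\nu}|\theta(e)|\le p^{-J(p-1)/p^{\nu+1}}\,p^{h(\nu+1)}|e|_0 .$$
So $J/p^{\nu}$ is bounded as $J\to\infty$, which contradicts $\nu=o(\log J)$. ∎

## Section 5: The Boundary of Weight Space

**Lemma 5.1.** *The coefficient $b_D$ is not divisible by $\varpi$.*

**Proof.** We first show, following [Liu-Wan-Xiao 17], that the bound (2.1) is attained infinitely often.

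Let $\psi\in\mathcal W$ have finite order and large conductor $p^m$. Put $M=p^m/q$ and $n=dM$, and let $T_\psi$ be the coordinate of $\psi$. Then
$$v(T_\psi)=\frac{p}{(p-1)M}<1,\qquad\mu(n)\,v(T_\psi)=\frac n2 .$$
Let $S_1$ and $S_2$ be the subspaces of $\Pi'$ on which the matrices $g\in K$ that are upper triangular modulo $p^m$ act by $\psi(g_{11})$ and $\psi(g_{22})$ respectively. Both have dimension $n$ and are stable under $U_p$. They are exchanged by $\omega=\left(\begin{smallmatrix}0&1\\p^m&0\end{smallmatrix}\right)$. On $S_1$,
$$\omega^{-1}U_p\,\omega\,U_p=\sum_{i,j=0}^{p-1}\begin{pmatrix}1&j/p\\0&1\end{pmatrix}\begin{pmatrix}1-ijp^{m-1}&-ij^2p^{m-2}\\ ip^m&1+ijp^{m-1}\end{pmatrix}=p,$$
because $\sum_i\psi(1-ijp^{m-1})=0$ for $j\ne0$. So the slopes on $S_1$ and on $S_2$ together add up to $n$.

The matrix estimate of Section 2 applies in both weights $(\psi,1)$ and $(1,\psi)$. It shows that the slopes on each space add up to at least $n/2$. Hence equality holds, and the Newton polygon of $F(T_\psi,X)$ touches the convex lower bound $\mu(\cdot)\,v(T_\psi)$ at $n$. It therefore has a vertex $n'\ge n$ on that bound. By (2.1) and $v(T_\psi)<1$, the coefficient of $T^{\mu(n')}$ in $c_{n'}$ is a unit. As $m$ grows we obtain arbitrarily large $n'$ with this property.

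For a Fredholm series $Q=\sum q_{i,n}T^iX^n$ and a real number $h$, put
$$w_h(Q)=\min_{i,n}\big(v(q_{i,n})+i-hn\big),\qquad\bar w_h(Q)=\min_{q_{i,n}\in\mathcal O^\times}(i-hn).$$
These are Gauss valuations of $Q$ and of its reduction modulo $\varpi$. So the difference $\bar w_h-w_h$ is additive in products, and it is nonnegative.

Take $h=\mu(n'+1)-\mu(n')$, which tends to infinity with $n'$. By (2.1) and the convexity of $\mu$,
$$w_h(F)\ge\mu(n')-hn'\ge\bar w_h(F).$$
Thus the difference vanishes for $F$, and hence for its factor $F_0$. If $\varpi$ divided $b_D$, we would have $\bar w_h(F_0)\ge-(D-1)h$, while $w_h(F_0)\le-Dh+O(1)$. This is impossible for large $h$. ∎

This completes the proof of Proposition 2.4, and hence of Theorem 2.1.

## Section 6: Completed Cohomology

Let $\widetilde H^j$ be the completed cohomology of $GL(3)/\mathbb Q$ at tame level $K^p$, with coefficients in $E$. It is an admissible unitary representation of $GL_3(\mathbb Q_p)$, and there is a spectral sequence [Emerton 06]
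$$\mathrm{Ext}^i_{\mathfrak{gl}_3}(V_\lambda,\widetilde H^j_{la})\Longrightarrow H^{i+j}(K^p,V_\lambda^\vee).$$
On the right, the level at $p$ is arbitrary.

The congruence subgroup property gives $\widetilde H^1=0$, and $\mathfrak{sl}_3$ acts trivially on $\widetilde H^0$. It follows, as in [Hill 07], that
$$H^2(K^p,V_\lambda^\vee)\longrightarrow\mathrm{Hom}_{\mathfrak{gl}_3}(V_\lambda,\widetilde H^2_{la}) \tag{6.1}$$
is injective. Its cokernel vanishes if $\dim V_\lambda>1$, and contains no cuspidal system in any case.

Let $\mathbf H\subset\widetilde H^2$ be the subspace fixed by the center of $GL_3(\mathbb Z_p)$. Let $P$ be the upper parabolic with Levi factor $GL(2)\times GL(1)$, and let $N_0$ be the group of $\mathbb Z_p$-points of its unipotent radical. Put
$$\Pi=\mathrm{Ord}_P(\mathbf H),$$
the part of $\mathbf H^{N_0}$ that is ordinary for $U_2$. It is an admissible unitary representation of the Levi factor ([Emerton 10], Theorem 3.4.8). Because we have fixed the action of the center, it remains admissible for $G=GL_2(\mathbb Q_p)$. The central element $p\in G$ acts as $U_2$, and $U_p$ acts as $U_1$.

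Let $\Pi_1\subset\Pi$ be the annihilator of the torsion submodule of $\Pi^*$. It is stable under $G$ and the $T(\ell,i)$. Its dual is torsion-free, and $\Pi/\Pi_1$ is torsion.

**Lemma 6.1.** *No cuspidal system of eigenvalues occurs in $\Pi_1$.*

**Proof.** Let $H$ be a small congruence subgroup of $GL_2(\mathbb Z_p)$. The module $\Pi_1^*$ embeds in a finite free module, so there is an $H$-map $C(H,E)^r\to\Pi_1$ with dense image.

Polynomial functions are dense in $C(H,E)$, and every polynomial $f$ is the limit of $f\cdot\det^{p^n}$. So $\Pi_1$ is topologically spanned by vectors $v$ that generate algebraic representations of $H$ of highest weight $(a,b)$ with $a\ge b>0$. For such a pair, $\lambda=(a,b,-a-b)$ is dominant and is not essentially selfdual.

The adjunction in Theorem 4.4.6 of [Emerton 10] gives a map $\mathrm{Ind}_{\bar P}^{GL_3}\Pi\to\mathbf H$. It sends to $v$ the function that is supported on $\bar PN_0$ and equal to $v$ on $N_0$. On its support this function agrees with an element of the algebraic induction $V_\lambda$, so it is locally algebraic. By (6.1), $v$ comes from $H^2(K^p,V_\lambda^\vee)$.

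This space has no cuspidal part, so it embeds in the cohomology of the Borel-Serre boundary. The boundary cohomology has a filtration of bounded length whose graded pieces come from tori and modular curves, and the $T(\ell,i)$ act semisimply on those pieces.

Let $\mathbb T$ be the profinite Hecke algebra of $\Pi_1$. Let $\mathcal J\subset\mathbb T$ be the intersection of the kernels of the Eisenstein systems occurring in $\Pi_1$. We have shown that a fixed power of $\mathcal J$ kills a dense subspace, so $\mathcal J$ is nilpotent. Every system occurring in $\Pi_1$ thus factors through $\mathbb T/\mathcal J$, which is a quotient of $\mathbb T^{Eis}$. Now apply Lemma 1.3. ∎

**Proof of Theorem 0.2.** The outer automorphism of $GL(3)$ exchanges the two slopes, so it suffices to treat slopes $(s,0)$. We may twist to weight $\lambda(g)$.

Through (6.1), evaluation on the highest weight vector sends such a cuspidal eigenclass to a vector of $\Pi(\kappa)$, where $\kappa(x)=x^g$. This vector is an eigenvector of the central element $p$, and an eigenvector of $U_p$ of slope $s$. By Lemma 6.1 its image in the torsion representation $\Pi/\Pi_1$ is nonzero.

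The integer weights lie in finitely many affinoids, so Theorem 2.1 leaves only finitely many $g$. Each $H^2(\lambda(g))$ is finite-dimensional, and the theorem follows. ∎

## Section 7: Rigidity and Examples

**Proof of Theorem 0.1.** Let $\varphi_0$ be the eigenpacket of the class and $\pi$ its cuspidal representation. By symmetry we may assume that the slopes are $(s,0)$ with $s>0$.

Let $(\varphi,x)$ be an arithmetic deformation of $\varphi_0$. Twisting by $\chi_2^{-1}$ preserves the arithmetic points, so we may assume that $\chi_2=1$. Then $\varphi_0$ has weight $\lambda(g_0)$ for some $g_0$, and we must show that $\varphi$ is constant.

Suppose that the arithmetic points of some neighborhood of $x$ give only finitely many eigenpackets. By density, each value of $\varphi$ then satisfies a nonzero polynomial over $\mathbb Q_p$. Since $A$ is a domain, $\varphi$ is constant.

Otherwise there are distinct arithmetic eigenpackets $\varphi_i$ converging pointwise to $\varphi_0$. For large $i$ they are cuspidal, by Lemma 1.3, and $v(\varphi_i(U))=s$. Choose an eigenclass for each $\varphi_i$. Its slopes add up to $s$, and by Theorem 0.2 both are positive for large $i$.

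These classes define points of the eigenvariety of $\widetilde H^2$. This space is finite over the character variety of the diagonal torus and has discrete fibers over weight space ([Emerton 06], Proposition 2.3.8). Over an affinoid of weights, its locus with both slopes in $[0,s]$ is quasi-compact. That locus is therefore finite over a neighborhood of $\lambda(g_0)$.

So a subsequence of our points converges. The limit is the system of eigenvalues of a locally analytic vector $v'\in\widetilde H^2$ that is fixed by the upper unipotent subgroup of $GL_3(\mathbb Z_p)$. It has weight $\lambda(g_0)$ and the same eigenvalues as $\pi$ away from $p$. Slopes are locally constant, so its slopes $s_1',s_2'$ are positive and add up to $s$.

By Lemma 1.2, both $s_1'$ and $s_2'$ are less than $g_0+1$. Let $Y_1,Y_2$ be the lowering operators for the simple roots. The vector $Y_j^{g_0+1}v'$ has $U_j$-slope $s_j'-g_0-1<0$, so it vanishes. Hence $v'$ is locally algebraic. By (6.1) and strong multiplicity one, it defines a refinement of $\pi$ with two positive slopes of sum $s$. This contradicts Lemma 1.2. ∎

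**Proof of Corollary 0.3(2).** Let the newform have weight $g+2$. Its adjoint lift is a twist of its symmetric square. The lift is cuspidal and selfdual of weight $\lambda(g)$, and its parameters at $p$ have valuations $-g-1,\ 0,\ g+1$. By (1.1), the ordering $(0,\,-g-1,\,g+1)$ has slopes $(g+1,0)$, so Theorem 0.1 applies.

Elliptic curves over $\mathbb Q$ without complex multiplication and with good ordinary reduction at $p$ give infinitely many examples. ∎

For instance, the symmetric square of $\Delta$ has an 11-adically rigid refinement of tame level 1.

**Proof of Corollary 0.3(1).** For unramified $p$, put $A_p=\alpha_1+\alpha_2+\alpha_3$. The numbers $pA_p$ are integers of a fixed number field $L$.

Suppose that $pA_p$ is a unit at some place above $p$. At that place one of the $\alpha_i$ has valuation $-1$. Put it first, and order the other two so that $\sigma_3\le1/2$. By (1.1) the slopes are $(0,s)$ with $s\ge1/2$, so this refinement is rigid.

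For the remaining primes that are unramified in $L$, the number $A_p$ is an algebraic integer. All Galois conjugates of $\pi$ are cuspidal [Clozel 90]. By the Rankin-Selberg bound, the primes at which some conjugate of $A_p$ exceeds $B$ in absolute value have upper density at most $[L:\mathbb Q]/B^2$. Only finitely many integers of $L$ have all conjugates bounded by $B$. It therefore suffices to show that $\{p:A_p=c\}$ has density zero for each $c$.

Let $\rho$ be the irreducible $\ell$-adic representation with Frobenius traces $A_p$. Its determinant has finite order. Let $\mathbf G^\circ$ be the identity component of its monodromy group.

We claim that $\mathbf G^\circ$ acts irreducibly. If not, then $\rho$ has finite image or is induced from a character of a cubic field. Such a character is algebraic ([Böckle-Hui 24], Theorem 1.1), and a cubic field has no CM subfield. So $\rho$ has finite image in either case.

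Now compare the functional equations of $L(s,\pi)$ and $L(s,\rho)$. The ratio of their archimedean $\gamma$-factors has a real divisor and is a finite product of non-archimedean $\gamma$-factors, so that divisor is zero. But the archimedean factor of $L(s,\pi)$ contains $\Gamma_{\mathbb C}(s+1)$, so its poles at $0$ and $-2$ have different orders. For an Artin representation these orders are equal. This proves the claim.

Differences of elements of $\mathbf G^\circ$ therefore span the full matrix algebra, and the trace is nonconstant on every component of the monodromy group. The Chebotarev theorem now gives density zero. ∎
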